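\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\be}{\beta}
\newcommand{\vep}{\varepsilon}
\newcommand{\ps}{\pi_\star}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\BP}{BP}

\title[Spin glasses on locally tree-like graphs]{Universality of the M\'ezard--Parisi free energy\\ on large locally tree-like graphs}
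\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ising spin glass with i.i.d.\ symmetric couplings on large $d$-regular graphs. Suppose that each coupling is non-zero with probability at most $1/4$. We prove that at every temperature, zero included, the free energy converges to one and the same M\'ezard--Parisi value on random lifts of any fixed graph, and more generally on random regular graphs with any planted structure of finitely many types. Further, the fraction of $d$-regular graphs on $n$ vertices whose free energy exceeds this value by a fixed amount decays faster than any exponential in $n$. The same results hold without dilution for even $d$, in a range of temperatures which for large $d$ extends far into the spin glass phase. The proof replaces the convexity needed for the usual interpolation by a positive definiteness property of the hierarchical cavity functional.
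\end{abstract}

\maketitle

\section{Introduction}

The \emph{Ising spin glass} on a finite graph $G=(V,E)$, at inverse temperature $\be>0$, is the random probability measure
\[
\nu_G(\sigma)=\frac1{Z_G}\exp\Big\{\be\sum_{e=uv\in E}J_e\sigma_u\sigma_v\Big\},\qquad \sigma\in\{-1,1\}^V .
\]
Here the couplings $J_e$ are i.i.d.\ copies of a symmetric variable $J$ with $0<\E|J|<\infty$. Its \emph{free energy} is
\[
F(G):=|V|^{-1}\,\E\log Z_G ,
\]
where the expectation is over the couplings alone. Thus $F$ is a deterministic function of the graph.

The cavity method computes such quantities from a recursion on a tree, and so suggests that they depend only on the local weak limit of the graphs. For the ferromagnet this is a theorem. The free energy is given by the Bethe formula on all locally tree-like sequences \cite{DM,DMS}. The local limit of the measure itself was found by Montanari, Mossel and Sly \cite{MMS} for regular trees and, under a continuity assumption, by Basak and Dembo \cite{BD} for general ones. These proofs rest on correlation inequalities, and without them universality may fail. For example, at low temperature the antiferromagnet has different free energies on a random regular graph and on a random bipartite regular graph.

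For the spin glass, whose solution on the Bethe lattice was proposed by M\'ezard and Parisi \cite{MP}, one expects the random signs to hide such global features of the graph. Montanari and Ren \cite{MR} confirm this at high temperature, namely for $J=\pm1$ and $\be<1/(4\sqrt{d-1})$, on $d$-regular graphs of sufficiently large girth. At low temperature the known results concern uniformly random graphs. There interpolation gives the M\'ezard--Parisi upper bounds \cite{FL,FLT,PT}. The matching lower bound for Erd\H{o}s--R\'enyi graphs was recently proved in \cite{OAI} and \cite{Pan}, and a variational formula of a different kind for random regular graphs appears in \cite{COP}. In these arguments the two ends of a new edge are drawn from the same distribution, which makes the error term a square. Already for bipartite graphs that term has no evident sign.

We prove here that the M\'ezard--Parisi value is insensitive to planted structure, and that it bounds the free energy of all but a super-exponentially small fraction of regular graphs. Throughout, $d\ge3$ is fixed and
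\[
\theta:=\tanh(\be J),\qquad \tau:=\E\theta^2 .
\]
We assume one of the following conditions.
\begin{itemize}
\item[(A)] $\P(J\neq0)\le 1/2$ and $\tau\le1/4$.
\item[(B)] $d$ is even and $\tau\le 1/(4\sqrt d)$.
\end{itemize}
Condition (A) holds at \emph{every} temperature for the bond-diluted model with $\P(J\ne0)\le1/4$. Condition (B) allows undiluted $\pm1$ or Gaussian couplings for $\be\le\frac12d^{-1/4}$. In comparison, the Kesten--Stigum point $(d-1)\tau=1$, which marks the spin glass transition, is then at $\be\sim d^{-1/2}$.

\subsection{Regular graphs with a planted structure}

We allow loops and multiple edges, and view a $d$-regular graph on $[n]$ as a \emph{pairing} of the $dn$ half-edges.

\begin{dfn}\label{dfn:pattern}
Fix a finite set of types with an involution $a\mapsto\bar a$. A \emph{pattern} is a list of $k$ vertices, each having $d$ half-edges with prescribed types. We require that the number $r_a$ of half-edges of type $a$ equals $r_{\bar a}$, and that it is even when $a=\bar a$. The associated random graph $G_N$ on $kN$ vertices is obtained from $N$ copies of the pattern, by choosing uniformly a pairing in which type $a$ is always joined to type $\bar a$.
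\end{dfn}

All these graphs converge locally weakly to the $d$-regular tree. A single type gives the configuration model, and two types exchanged by the involution give the random bipartite regular graph. Giving each half-edge of a $d$-regular graph its own type produces the random $N$-lift of that graph. Planted colorings, planted bisections and regular block models are further examples.

\subsection{The M\'ezard--Parisi functional and main results}

Fix $K\ge2$ and set $m_j:=j/K$ for $1\le j\le K$. Given $\sigma$-fields $\cF_1\subseteq\dots\subseteq\cF_K$, the \emph{nested means} of an $\cF_K$-measurable variable $W$ are
\begin{equation}\label{eq:nested}
\cE_KW:=W,\qquad \cE_{j-1}W:=\frac1{m_j}\log\E\big[e^{m_j\cE_jW}\,\big|\,\cF_{j-1}\big].
\end{equation}
We specify the filtration by assigning a \emph{level} to each variable, with $\cF_j$ generated by the variables of level at most $j$.

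\begin{dfn}
Let $\cX_K:=[-1,1]$, and let $\cX_{j-1}$ be the compact space of probability measures on $\cX_j$. A \emph{message law} is an element $\pi\in\cX_0$. It generates a chain $x_1\sim\pi$, $x_2\sim x_1,\dots,x_K\sim x_{K-1}$, in which $x_j$ has level $j$. For independent chains $x^a$ generated by $\pi_a$, set
\[
T(\pi_1,\dots,\pi_r):=-\E\,\cE_1\sum_{a=1}^r\log(1+\theta_a\sigma x_K^a),\qquad
\ip{\pi_1}{\pi_2}:=-\E\,\cE_1\log(1+\theta_1x^1_Kx^2_K).
\]
Here the $\theta_a$ are independent copies of $\theta$ of level $1$, and $\sigma$ is an independent uniform sign of level $K$. Finally, let
\begin{equation}\label{eq:fK}
f_K:=\max_{\pi\in\cX_0}\Big\{T(\underbrace{\pi,\dots,\pi}_{d})-\frac d2\ip\pi\pi\Big\},\qquad
\Phi_K:=\log2+\frac d2\,\E\log\cosh(\be J)-f_K .
\end{equation}
\end{dfn}

Thus $\Phi_K$ is the minimum of the M\'ezard--Parisi functional with equally spaced Parisi parameters. Our first result is that its limit is the free energy for every pattern.

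\begin{thm}\label{thm:limit}
Assume (A) or (B). Then $\Phi:=\lim_K\Phi_K$ exists, and for every pattern $F(G_N)\to\Phi$ in probability as $N\to\infty$.
\end{thm}

Each ensemble of Definition~\ref{dfn:pattern} occupies a fraction $e^{-O(n)}$ of all pairings. The upper bound in fact holds on any family of that size, however it is defined.

\begin{thm}\label{thm:upper}
Assume (A) or (B). For any $\vep>0$, $C_0<\infty$ and all large $n$, the fraction of pairings $G$ on $n$ vertices with $F(G)>\Phi+\vep$ is at most $e^{-C_0n}$. The same holds for the fraction of simple $d$-regular graphs.
\end{thm}

The ground state energy $e(G):=|V|^{-1}\E\max_\sigma\sum_{e=uv}J_e\sigma_u\sigma_v$ is within $\be^{-1}\log 2$ of $\be^{-1}F(G)$. Letting $\be\to\infty$ therefore gives the following.

\begin{cor}
If $\P(J\ne0)\le1/4$, then $e_\star:=\lim_{\be\to\infty}\Phi/\be$ exists, and both theorems hold with $e(\cdot)$ and $e_\star$ in place of $F(\cdot)$ and $\Phi$.
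\end{cor}

\begin{rmk}
For the constant message $x_K\equiv\eta$, the expression maximized in \eqref{eq:fK} equals $\frac d4\tau((d-1)\tau-1)\eta^4+O(\eta^6)$. Hence $\Phi$ is strictly below the annealed value whenever $(d-1)\tau>1$. Such parameters are allowed by (A) for all $d\ge6$, and by (B) for even $d\ge18$.
\end{rmk}

\begin{rmk}
We do not prove that $F(G_n)\to\Phi$ along \emph{every} locally tree-like $d$-regular sequence. Our upper bound leaves out a super-exponentially small set of graphs, and our lower bound is for the ensembles of Definition~\ref{dfn:pattern}. Nor do we reach zero temperature without dilution. Conditions (A) and (B) are used only in Proposition~\ref{prop:vertex}.
\end{rmk}

\begin{rmk}
For dense models with several species, non-convex interactions were treated by Mourrat \cite{Mou}, Bates and Sohn \cite{BS}, and Chen, Issa and Mourrat \cite{CIM}; see also \cite{BM}, and \cite{EA} for lattices of diverging dimension. The work \cite{CIM} exploits a convexity of the one-spin functional that is special to Ising spins, and Lemma~\ref{lem:pd} is a sparse counterpart of that idea. At fixed degree the functional $T$ is multilinear rather than convex, which is the obstacle overcome in Proposition~\ref{prop:vertex}. The strategy of imposing a finite hierarchy with equally spaced levels, perturbing it, and obtaining independent messages on average over the branching levels is that of \cite{OAI}. We implement it differently, since we need a statement that is uniform over all Hamiltonians.
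\end{rmk}

\noindent\textbf{Outline of the paper.}
\begin{itemize}
\item In \S\ref{sec:indep} we construct a small perturbation under which, for any Hamiltonian, the hierarchical messages of typical sites are nearly independent (Proposition~\ref{prop:indep}).
\item In \S\ref{sec:pd} we show that $T$ is positive definite up to affine terms (Lemmas \ref{lem:pd} and \ref{lem:L}). This turns inequalities between polynomials into inequalities between message laws, and yields two bounds at a vertex whose remainders telescope over the graph (Proposition~\ref{prop:vertex}).
\item In \S\ref{sec:upper} a counting argument shows that the cavity equations hold on all but super-exponentially few graphs. The first vertex bound then gives a sign to the interpolation error, which proves the upper bound.
\item In \S\ref{sec:lower} we combine the second vertex bound with a cavity computation in the style of \cite{ASS} to get the lower bound.
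\end{itemize}

Replacing $J$ by $J1_{\{|J|\le R\}}$ preserves (A) and (B). It changes $F(G)$ and $\Phi_K$ by at most $2d\be\,\E[|J|1_{\{|J|>R\}}]$, uniformly in $G$ and $K$. So we assume hereafter that $|\theta|\le\bar\theta<1$.

\section{Independence of the cavity messages}\label{sec:indep}

We now allow the levels $-K<j\le K$, with $m_j:=1/K$ for $j\le1$ and with $\cF_{-K}$ trivial. The \emph{prior} is a product measure. The nested means \eqref{eq:nested} are denoted by $\cE_j$ under the prior, and by $\cE_j^Q$ under another measure $Q$. The \emph{Gibbs measure} of a bounded variable $H$ has density $\exp\sum_jm_j(\cE_jH-\cE_{j-1}H)$ with respect to the prior. We write $\|\cdot\|_\infty$ for the supremum norm, and start with some standard facts.

\begin{lem}\label{lem:calc}
Let $Q$ be the Gibbs measure of $H$, let $W$ be bounded, and set $X_j:=\cE_j^QW$.

(a) We have $\cE_j(H+W)=\cE_jH+X_j$. Given $\cF_j$, the Gibbs measure of $H+W$ has density
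\[
\exp\sum_{i>j}m_i(X_i-X_{i-1})=\exp\Big\{W-m_{j+1}X_j-\sum_{j<i<K}(m_{i+1}-m_i)X_i\Big\}
\]
with respect to $Q$.

(b) $0\le X_j-\E_Q[W|\cF_j]\le\frac12\|W\|_\infty^2$.

(c) With $Q$ fixed, moving each $m_i$ by at most $\eta$ within $(0,1]$ changes $X_j$ by at most $C\eta$, where $C$ depends only on $\|W\|_\infty$.

(d) Suppose that $H$ depends on variables $g_u$ of level $j$ only through a term $\sum_ug_uO_u$. Let $M_i:=(\E_Q[O_u|\cF_i])_u$. Then $\nabla_g\cE_jH=M_j$, and
\[
\nabla_g^2\cE_jH=\sum_{i>j}m_i\,\E_Q[(M_i-M_{i-1})(M_i-M_{i-1})^{\sf T}|\cF_j]\succeq K^{-1}\Cov_Q((O_u)_u|\cF_j).
\]
\end{lem}

\noindent\emph{Proof}: Parts (a) and (d) follow from \eqref{eq:nested} by backward induction. Part (b) follows from Jensen's inequality, which places $X_j$ between $\E_Q[W|\cF_j]$ and $\log\E_Q[e^W|\cF_j]$, and from Hoeffding's lemma.

For (c), let $R=\|W\|_\infty$ and $D_i=X_i-X_{i-1}$. Let $\E'$ denote expectation given $\cF_j$ under $Q$ tilted by $\exp\sum_{i>j}m_iD_i$. Then $\partial X_j/\partial m_i=\E'D_i/m_i$ for $i>j$. Since $\E'e^{-m_iD_i}=1$, this derivative lies in $[0,e^{2R}\E'D_i^2]$. Also, $X_i+R$ is a submartingale with values in $[0,2R]$ under the tilted measure, so $\sum_i\E'D_i^2\le4R^2$. \qed

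\begin{dfn}
A \emph{system} on $n$ sites is a bounded function $H_0$ of independent variables of levels $1,\dots,K$, which include uniform spins $\sigma_1,\dots,\sigma_n$ of level $K$. A \emph{probe of size $\delta$} consists of finitely many further independent variables, called marks, each with a level, and a function $R$ of one spin and these marks, with $\|R\|_\infty\le\delta$. We give each site an independent copy of the marks, and let $Q$ be the Gibbs measure of $H:=H_0+\sum_uR_u$.

Let $j_0$ be independent and uniform on $\{-K,\dots,-1\}$. The \emph{label} consists of $j_0$ and the marks of level at most $j_0$. The \emph{message law of site $u$} is the function $p_u\in\cX_0$ of the label defined by
\[
x^u_K:=\sigma_u,\qquad x^u_j:={\rm Law}_Q(x^u_{j+1}|\cF_j)\quad(1\le j<K),\qquad p_u:={\rm Law}_Q(x_1^u|\cF_{j_0}).
\]
\end{dfn}

Fix a compact metric space $Y$ and a continuous $W:\{-1,1\}^d\times Y\to\R$. An \emph{auxiliary variable} is a $Y$-valued function $y$ of new independent variables of levels $1,\dots,K$. For independent chains $x^a$ generated by the message laws $p_{u_a}$, set
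\[
W[p_{u_1},\dots,p_{u_d};y]:=\E\,\cE_1W(x_K^1,\dots,x_K^d,y).
\]

\begin{prop}\label{prop:indep}
For any $\delta>0$ and all large $K$, there exist a probe of size $\delta$ and an integer $n_0$ such that every system on $n\ge n_0$ sites satisfies
\begin{equation}\label{eq:indep}
\frac1{n^d}\sum_{u_1,\dots,u_d}\E\sup_y\Big|\cE^Q_{j_0}W(\sigma_{u_1},\dots,\sigma_{u_d},y)-W[p_{u_1},\dots,p_{u_d};y]\Big|\le\delta .
\end{equation}
The expectation is over the label, under $Q$.
\end{prop}

For the rest of this section, expectations are under $Q$ unless indicated otherwise. We first reduce the number of levels. Fix $L\ge2$. Take independent $U_\ell$ uniform on $(\frac{\ell-1}L,\frac\ell L]$, and set $j_\ell:=\lceil KU_\ell\rceil$ for $1\le\ell<L$, and $j_L:=K$. Define
\[
\zeta^u_L:=\sigma_u,\qquad \zeta^u_\ell:={\rm Law}_Q(\zeta^u_{\ell+1}|\cF_{j_\ell})\quad(0\le\ell<L).
\]
The variable $\zeta^u_\ell$ takes values in a compact space that does not depend on $K$. Let $\cA_L$ consist of all functions on $\{-1,1\}$, and let $\cA_\ell$ be the algebra generated by the maps $\zeta\mapsto\int\varphi\,d\zeta$ with $\varphi\in\cA_{\ell+1}$. By the Stone--Weierstrass theorem, $\cA_\ell$ is dense in the continuous functions.

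We build the probe in stages. A \emph{scheme} is a finite list of triples $(\lambda_i,t_i,O_i)$, where $\lambda_i,t_i\in(0,1)$ and $O_i$ is a function of a spin $\sigma$ and signs $s_1,\dots,s_{i-1}$. We require that
\begin{equation}\label{eq:budget}
\sum_i\lambda_i\|O_i\|_\infty<\delta,\qquad \sum_{i'>i}\lambda_{i'}\|O_{i'}\|_\infty<\lambda_i^2\quad\text{for all }i .
\end{equation}
Any function of $\sigma$ and the $s_i$ is called an \emph{observable}. A probe is \emph{compatible} with the scheme if its marks include uniform signs $s_i$ of levels $\lceil t_iK\rceil$, and
\[
R=\sum_i\lambda_is_iO_i+R',
\]
where \eqref{eq:budget} remains true after adding $\|R'\|_\infty$ to the left sides. A scheme can always be extended by a triple with small enough $\lambda$. A probe compatible with the extension is compatible with the original scheme.

The next lemma shows that nonlinear functions of the conditional laws are close to conditional means of observables, which do not depend on $K$.

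\begin{lem}\label{lem:obs}
Let $1\le\ell\le L$, $\varphi\in\cA_\ell$ and $\eta>0$. Every scheme has an extension, together with an observable $O$ chosen from a finite set as a function of $U_\ell,\dots,U_{L-1}$, with the following property. For all large $K$, every system, every compatible probe and every site $u$,
\[
\big\|\varphi(\zeta^u_\ell)-\E[O_u|\cF_{j_\ell}]\big\|_2\le\eta ,
\]
where the norm includes the average over the $U$'s.
\end{lem}

\noindent\emph{Proof}: We use backward induction on $\ell$, the case $\ell=L$ being trivial. The property passes from $\varphi\in\cA_{\ell+1}$ to $\zeta\mapsto\int\varphi\,d\zeta$ by conditioning, and it is preserved by linear combinations. It remains to treat a product $\varphi\varphi'$. Approximate $\varphi$ using $O$. Then approximate $\varphi'$ using $O'$, with an error that is small compared to $1/\|O\|_\infty$. Both observables range over a finite set $\cO$. We drop the site index, write $j=j_\ell$, and let $M_i$, $M_i'$ be the conditional means of $O$, $O'$ given $\cF_i$. It suffices to approximate $M_jM'_j$. Implicit constants below depend only on $\cO$.

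Suppose that we append a triple $(\lambda,t,O)$, whose sign $s$ has level $a=\lceil tK\rceil>j$. Let $Q^0$ be the Gibbs measure obtained by deleting, at site $u$, this term and all later ones, including $R'$. The deleted part is $\lambda sO+O(\lambda^2)$, and under $Q^0$ the sign $s$ is uniform and independent of everything else. Let $M_i^0:=\E_{Q^0}[O|\cF_i]$. By Lemma~\ref{lem:calc}(b), the nested means of the deleted part are $\lambda sM^0_i1_{\{i\ge a\}}+O(\lambda^2)$. By Lemma~\ref{lem:calc}(a), the density of $Q$ with respect to $Q^0$ given $\cF_j$ is thus
\[
1+\lambda s\Big(O-\frac1K\sum_{i=a}^{K-1}M_i^0\Big)+O(\lambda^2).
\]
The same lemma shows that conditional means under $Q$ and $Q^0$ differ by $O(\lambda)$. Hence
\begin{equation}\label{eq:response}
\E\big[\lambda^{-1}sO'\,\big|\,\cF_j\big]=\E\Big[OO'-\frac1K\sum_{i=a}^{K-1}M_iM_i'\,\Big|\,\cF_j\Big]+O(\lambda).
\end{equation}

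Now fix $0<h<1/(3L)$. Append such a triple, with $\lambda\le h^2$, for each $O\in\cO$ and each $t\in h\mathbb N\cap(0,1)$. Let $t$ be the first of these grid points with $t\ge U_\ell+h$. Let $(\lambda,s,a)$ correspond to $(t,O)$, and $(\lambda',s',a')$ to $(t+h,O)$. Set
\[
O'':=h^{-1}(s/\lambda-s'/\lambda')\,O'.
\]
For $K\ge h^{-2}$ we have $a>j$. Subtracting two instances of \eqref{eq:response} then gives
\[
\E[O''|\cF_j]=\frac1{a'-a}\sum_{i=a}^{a'-1}\E[M_iM'_i|\cF_j]+O(h).
\]
For $a\le i<a'$, the difference $\E[M_iM_i'|\cF_j]-M_jM_j'$ equals $\E[(M_i-M_j)(M_i'-M_j')|\cF_j]$. Its $L^1(Q)$ norm is at most $\sum_{O\in\cO}\E(M_{a'}^2-M_j^2)$. Since $i\mapsto\E M_i^2$ is bounded and non-decreasing, and $a'\le\lceil K(U_\ell+3h)\rceil$, the average of this bound over $U_\ell$ is $O(Lh)$. The difference is also $O(1)$ pointwise, so taking $h$ small completes the proof. \qed

\begin{lem}\label{lem:cov}
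Fix $\eta>0$ and finitely many pairs $(\ell,\varphi)$ with $0\le\ell<L$ and $\varphi\in\cA_{\ell+1}$. For all large $K$ there is a probe of size $\delta$ such that, for all large $n$, every system and each pair,
\[
\E\big\|\Cov\big((\varphi(\zeta^u_{\ell+1}))_{u\le n}\,\big|\,\cF_{j_\ell}\big)\big\|_{\rm op}\le\eta n .
\]
The expectation includes the average over $j_0,\dots,j_{L-1}$.
\end{lem}

\noindent\emph{Proof}: Apply Lemma~\ref{lem:obs} to the functions $\varphi$ in turn, with accuracy $\sqrt{\eta}/2$, and let $\cO$ collect all the resulting observables. Given $K$, add a mark $g_{j,O}$ of level $j$ for each $-K<j\le K$ and $O\in\cO$, with density $\rho(g)\propto(1-g^2)^3$ on $[-1,1]$. Take $R':=\kappa\sum_{j,O}g_{j,O}O$, with $\kappa>0$ so small that the probe is compatible.

The covariance matrix of the approximation errors has expected trace at most $\eta n/4$, and conditioning on $\cF_{j_{\ell+1}}$ can only decrease a covariance matrix. It therefore suffices to prove that $\E\|\Cov(\mathbf O|\cF_j)\|_{\rm op}\le\eta n/4$, for $\mathbf O=(O_u)_u$ and $j=j_\ell$. The choice of $O$ is independent of $j$, so we may fix it. With $M_i=\E[\mathbf O|\cF_i]$,
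\begin{equation}\label{eq:split}
\Cov(\mathbf O|\cF_j)=\Cov(M_{j+1}|\cF_j)+\E[\Cov(\mathbf O|\cF_{j+1})|\cF_j].
\end{equation}
Each value of $j$ has probability at most $L/K$. By orthogonality of martingale increments, the first term has expected trace at most $nL\|O\|_\infty^2/K$. This is below $\eta n/8$ for large $K$.

For the second term, let $g$ be the vector of the marks $g_{j+1,O}$ at the $n$ sites. By Lemma~\ref{lem:calc}(d), $\nabla_gM_{j+1}=\kappa\Sigma$ for a matrix $\Sigma\succeq K^{-1}\Cov(\mathbf O|\cF_{j+1})$. Condition on all other variables of level at most $j+1$. Then $g$ has density $e^{-S}$, where
\[
S=-\sum_u\log\rho(g_u)-m_{j+1}\cE_{j+1}H+{\rm const}.
\]
The function $\cE_{j+1}H$ is convex in $g$, and the conditional density of each $g_u$ is at most $e^{2\delta}\rho$. So for a unit vector $c$, integration by parts gives
\[
\E(\partial_cS)^2=\E\,\partial_c^2S\le-\sum_uc_u^2\,\E(\log\rho)''(g_u)\le C.
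\]
A second integration by parts gives
\[
\kappa\,\E[c^{\sf T}\Sigma c]=\E[(c\cdot M_{j+1})\,\partial_cS]\le\|O\|_\infty\sqrt{Cn}.
\]
Hence the second term of \eqref{eq:split} has operator norm at most $K\kappa^{-1}\|O\|_\infty\sqrt{Cn}$, which is $o(n)$. \qed

\medskip
\noindent\emph{Proof of Proposition~\ref{prop:indep}}: In both terms of \eqref{eq:indep}, replace the parameter of each level in $(j_{\ell-1},j_\ell]$ by $\ell/L$. (In the second term, the outer expectation corresponds to the limiting parameter $0$ at level $1$.) By Lemma~\ref{lem:calc}(c) this costs at most $C/L$ when $K\ge 2L$. We fix $L$ so that the cost is below $\delta/2$.

Levels with equal parameters merge. Let $X_\ell$ be the resulting nested mean of $W(\sigma_{u_1},\dots,\sigma_{u_d},y)$ given $\cF_{j_\ell}$. Define continuous functions by $W_L:=W$ and
\[
W_{\ell-1}(\zeta^1,\dots,\zeta^{d+1}):=\frac L\ell\log\int e^{\ell W_\ell/L}\,d\zeta^1\cdots d\zeta^{d+1}.
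\]
Let $\zeta^y_\ell$ be the successive conditional laws of $y$, and write $\boldsymbol\zeta_\ell=(\zeta^{u_1}_\ell,\dots,\zeta_\ell^{u_d},\zeta^y_\ell)$. Given the label, $(x^u_j)_j$ is the chain generated by $p_u$, and it is Markov with respect to $(\cF_j)$. So the second term of \eqref{eq:indep} has become $W_0(\boldsymbol\zeta_0)$, while the first has become $X_0$.

Approximate each $e^{\ell W_\ell/L}$ uniformly, to within $\eta'$, by a finite sum of products $\varphi_1\otimes\dots\otimes\varphi_d\otimes\psi$, with $\varphi_i\in\cA_\ell$ and $\psi$ continuous. The factor $\psi(\zeta^y_\ell)$ is conditionally independent of the others. We split off the remaining factors one at a time. Backward induction then gives $|X_\ell-W_\ell(\boldsymbol\zeta_\ell)|\le\Delta_\ell$, where $\Delta_L=0$ and
\[
\Delta_{\ell-1}=C\,\E[\Delta_\ell|\cF_{j_{\ell-1}}]+C\eta'+C'\sum\Big|\Cov\Big(\varphi_i(\zeta_\ell^{u_i}),\prod_{i'<i}\varphi_{i'}(\zeta_\ell^{u_{i'}})\,\Big|\,\cF_{j_{\ell-1}}\Big)\Big|.
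\]
The sum is over the products and over $i\le d$. The constant $C$ depends only on $W$ and $L$, and $C'$ depends also on the approximations. Note that $\Delta_\ell$ does not involve $y$.

For any variables $Z_u$ and $Z'$ we have $\sum_u\Cov(Z_u,Z')^2\le\|Z'\|_\infty^2\|\Cov((Z_u)_u)\|_{\rm op}$. We use this for the sum over $u_i$ and apply Lemma~\ref{lem:cov}. The average of $\E\Delta_0$ over $u_1,\dots,u_d$ is then at most $C''\eta'+C'''\sqrt\eta$, where $C''$ depends only on $W$ and $L$. It remains to choose $\eta'$ small, and then $\eta$ small. \qed

\section{Positive definiteness of the vertex functional}\label{sec:pd}

In this section $K$ is fixed. We extend $T$ and $\ip\cdot\cdot$ multilinearly to signed measures on $\cX_1$. The first assertion below is the positivity behind the bounds of \cite{FL,PT}.

\begin{lem}\label{lem:edge}
The form $\ip\cdot\cdot$ is positive semidefinite. With $\|\mu\|^2:=\ip\mu\mu$, we have $T(\mu,\mu)\le\tau\|\mu\|^2$ for every finite signed measure $\mu$.
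\end{lem}

\noindent\emph{Proof}: For $|a|<1$, consider the kernel $\Psi_j(x_j,x_j'):=1-\exp\{m_j\cE_j\log(1-ax_Kx'_K)\}$ on $\cX_j$. It satisfies
\[
\Psi_K=ax_Kx_K',\qquad \Psi_{j-1}=1-(1-\E[\Psi_j|\cF_{j-1}])^{m_{j-1}/m_j}.
\]
The functions $1-(1-r)^\gamma$, for $0<\gamma<1$, and $-\log(1-r)$ have non-negative Taylor coefficients. Products and independent averages preserve positive semidefinite kernels. Hence
\[
-\cE_1\log(1-ax_Kx_K')=\sum_{k\ge1}a^kB_k(x_1,x_1')
\]
with each $B_k$ positive semidefinite. All series converge absolutely, by comparison with the case $x_K=x_K'\equiv1$. By the symmetry of $\theta$, we get $\|\mu\|^2=\sum_{k\ {\rm even}}(\E\theta^k)B_k(\mu,\mu)$. Averaging over $\sigma$ shows likewise that $T(\mu,\mu)=\sum_{k\ {\rm even}}(\E\theta^k)^2B_k(\mu,\mu)$. Finally, $0\le\E\theta^k\le\tau$ for even $k\ge2$. \qed

\medskip
A \emph{field} of level $j$ is an element of $\cX_j$ whose chain ends in $[-\bar\theta,\bar\theta]$. Negation acts on fields by push-forward. For finite multisets $\xi,\xi'$ of fields, let $\xi-\xi'$ denote the union of $\xi$ and $-\xi'$. A function $\Psi$ of multisets is \emph{positive definite} if it is even and $(\xi,\xi')\mapsto\Psi(\xi-\xi')$ is a positive semidefinite kernel. Sums, products and limits preserve this property. Running independent chains $x^a$ from the elements of $\xi$, set
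\[
Y_j(\xi):=\exp\Big\{m_j\cE_j\sum_a\log(1+\sigma x^a_K)\Big\}\quad(1\le j<K),\qquad Y_K(\xi):=\frac12\sum_{\sigma=\pm1}\prod_a(1+\sigma x^a_K).
\]

\begin{lem}\label{lem:pd}
For each $j$ we can write $Y_j=U-\Psi$, where $\Psi\ge0$ is positive definite and
\[
U(\xi)=c\,\big(A(\xi)+A(-\xi)\big),\qquad A(\xi)=\prod_{x\in\xi}a(x),
\]
with $c>0$ and $\log a$ bounded.
\end{lem}

\noindent\emph{Proof}: We use two facts about functions on $\R$. First, $\cosh^{-r}$ is positive definite for $r>0$, since its Fourier transform is a positive multiple of $|\Gamma((r+i\omega)/2)|^2$. Second, for $0<\gamma<1$, so is the function
\[
w(h):=2\cosh(\gamma h)-(2\cosh h)^\gamma\ge0.
\]
Indeed, $w$ vanishes at infinity and $\gamma^2w-w''=2^\gamma\gamma(1-\gamma)\cosh^{\gamma-2}$. So $w$ is a positive multiple of the convolution $e^{-\gamma|\cdot|}*\cosh^{\gamma-2}$.

Any $U$ of the stated form equals $2c\,\Lambda\cosh h$, where $\Lambda(\xi)=\sqrt{A(\xi)A(-\xi)}$ and $h(\xi)=\frac12\log(A(\xi)/A(-\xi))$. These satisfy
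\[
\Lambda(\xi-\xi')=\Lambda(\xi)\Lambda(\xi'),\qquad h(\xi-\xi')=h(\xi)-h(\xi').
\]
Hence $U^{-r}$ and $\Lambda^\gamma w(h)$ are positive definite.

The lemma holds for $j=K$ with $\Psi=0$. Assume it for $j$, and average over the independent transitions from level $j-1$ to level $j$. This preserves the product form of $A$ and the positive definiteness of $\Psi$, so we keep the same letters for the averaged functions. Let $\gamma=m_{j-1}/m_j$. Since $0\le\Psi<U$,
\[
Y_{j-1}=(U-\Psi)^\gamma=c^\gamma\big(A(\xi)^\gamma+A(-\xi)^\gamma\big)-\Big[(c\Lambda)^\gamma w(h)+\sum_{k\ge1}\Big|\binom\gamma k\Big|\,\Psi^kU^{\gamma-k}\Big].
\]
Every term in the square brackets is non-negative and positive definite. \qed

\medskip
Set $I:=[0,1]$ if $\P(J\ne0)\le1/2$, and $I:=[-1,1]$ otherwise. Given message laws $\pi_1,\dots,\pi_r$, we define a linear functional $\cL$ on polynomials in variables $x_1,\dots,x_r$. Its value on $\prod_ix_i^{k_i}$ is $T$ evaluated at the list in which each $\pi_i$ appears $k_i$ times, and $\cL[1]=0$.

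\begin{lem}\label{lem:L}
Suppose that a polynomial $P$ is non-negative on $I^r$, and that $P$ and $\nabla P$ vanish at $\mathbf 1=(1,\dots,1)$. Then $\cL[P]\ge0$.
\end{lem}

\noindent\emph{Proof}: Consider first $I=[-1,1]$. Let $\xi_{\mathbf k}$ be a multiset of independent fields of level $1$, of which $k_i$ are distributed as $\theta$ times a sample from $\pi_i$. Its law is invariant under negation, and $m_1\cL[x^{\mathbf k}]=-\E\log Y_1(\xi_{\mathbf k})$. In the notation of Lemma~\ref{lem:pd},
\[
-\log Y_1=-\log(2c\Lambda)+\lim_{\eta\downarrow0}\big(\Psi_\eta-\eta^{-1}\big),\qquad \Psi_\eta:=\frac{(\cosh h)^{-\eta}}\eta+\sum_{k\ge1}\frac{(\Psi/U)^k}k .
\]
The expectation of $\log(2c\Lambda(\xi_{\mathbf k}))+\eta^{-1}$ is affine in $\mathbf k$. It thus contributes to $\cL[P]$ only through $P(\mathbf 1)$ and $\nabla P(\mathbf 1)$, which vanish. So it suffices to prove that $\cL_\eta[P]\ge0$, where $\cL_\eta[x^{\mathbf k}]:=\E\Psi_\eta(\xi_{\mathbf k})$.

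The function $\Psi_\eta$ is positive definite. Also, $\xi_{\mathbf k+\mathbf k'}$ has the law of $\xi_{\mathbf k}-\xi'_{\mathbf k'}$, with $\xi'$ an independent copy. Hence $(f,g)\mapsto\cL_\eta[fg]$ is a semi-inner product on polynomials, with seminorm $|\cdot|$. The series in $\Psi_\eta$ sums to $\log(U/Y_1)$, so $\cL_\eta[x^{\mathbf k}]$ grows at most linearly in $\mathbf k$. Iterating the Cauchy--Schwarz inequality gives
\[
|x_if|\le|f|^{1-2^{-l}}\,|x_i^{2^l}f|^{2^{-l}},
\]
and letting $l\to\infty$ we get $|x_if|\le|f|$. The multiplications by $x_i$ are therefore commuting self-adjoint contractions. By the spectral theorem, $\cL_\eta$ is integration against a positive measure on $[-1,1]^r$ (compare \cite{BCR}), and the claim follows.

If $\P(J\ne0)\le1/2$, then the law of $\theta$ is an equal mixture of $\delta_0$ and another symmetric law. Let $\tilde\cL$ be the functional built from the latter. A zero field has no effect, so $\cL[P]=\tilde\cL[P((\mathbf 1+x)/2)]$, and the first case applies. \qed

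\medskip
Given message laws $z_1,\dots,z_{d-1}$, consider the Gibbs measure of $\sum_a\log(1+\theta_a\sigma x^a_K)$. The successive conditional laws of $\sigma$ define an $\cF_1$-measurable element of $\cX_1$. We denote its law under the prior by $\BP(z_1,\dots,z_{d-1})$. By Lemma~\ref{lem:calc}(a), for every message law $\pi$,
\begin{equation}\label{eq:BP}
\ip{\BP(z_1,\dots,z_{d-1})}{\pi}=T(z_1,\dots,z_{d-1},\pi)-T(z_1,\dots,z_{d-1}).
\end{equation}
Let $\ps$ be a maximizer in \eqref{eq:fK}, which exists by compactness, and let $o_\star:=\BP(\ps,\dots,\ps)$. First order optimality gives $\ip{o_\star-\ps}{\pi-\ps}\le0$ for all $\pi$. Taking $\pi=o_\star$ shows that $\|o_\star-\ps\|=0$. Global optimality can be written as
\begin{equation}\label{eq:opt}
B(\pi):=T(\pi,\dots,\pi)-T(\ps,\dots,\ps)-d\ip\ps{\pi-\ps}\le\frac d2\|\pi-\ps\|^2 .
\end{equation}

\begin{prop}\label{prop:vertex}
Assume (A) or (B). For any message laws $z_1,\dots,z_d$, let $o_i:=\BP(z_j:j\ne i)$. Then
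\begin{align}
\sum_i\ip{z_i-\ps}{o_i-\ps}&\ge\frac12\sum_i\big(\|o_i-\ps\|^2-\|z_i-\ps\|^2\big),\label{eq:v1}\\
T(z_1,\dots,z_d)-\frac12\sum_i\ip{z_i}{o_i}&\le f_K+\frac14\sum_i\big(\|z_i\|^2-\|o_i\|^2\big).\label{eq:v2}
\end{align}
\end{prop}

\noindent\emph{Proof}: A bar denotes an average over $i$. Set
\[
n_z:=d\|\bar z-\ps\|^2,\qquad V_z:=\sum_i\|z_i-\bar z\|^2,\qquad N_z:=n_z+V_z=\sum_i\|z_i-\ps\|^2,
\]
and define $n_o,V_o,N_o$ in the same way. Let $X$ be the left side of \eqref{eq:v1}, and put
\[
X_0:=d\ip{\bar z-\ps}{\bar o-\ps},\qquad M:=T(z_1,\dots,z_d)-T(\ps,\dots,\ps)-d\ip\ps{\bar z-\ps}.
\]
After expanding the squares, the two claims read
\begin{equation}\label{eq:claims}
X\ge\tfrac12(N_o-N_z),\qquad M-\tfrac12X\le\tfrac14(N_z-N_o).
\end{equation}

Attach the variables $x_i$, $w_i$, $y$ to the laws $z_i$, $o_i$, $\ps$. Write $P=\prod_jx_j$, $P_i=\prod_{j\ne i}x_j$, $\bar P=d^{-1}\sum_iP_i$ and $v=\sum_i(x_i-\bar x)^2$. In each polynomial inequality below, the difference of the two sides vanishes together with its gradient at $\mathbf 1$. So by Lemma~\ref{lem:L} we may apply $\cL$ to it. If the variables $x,x'$ stand for the laws $\pi,\pi'$, then Lemma~\ref{lem:edge} and \eqref{eq:BP} give
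\begin{equation}\label{eq:dict}
\begin{gathered}
\cL[(x-x')^2]\le\tau\|\pi-\pi'\|^2,\\
\cL[(x-x')P_i]=\ip{o_i}{\pi-\pi'},\qquad\cL[(x-x')y^{d-1}]=\ip\ps{\pi-\pi'}.
\end{gathered}
\end{equation}
This applies also to $\bar x$ and $\bar w$, which stand for $\bar z$ and $\bar o$.

\smallskip
\noindent$\bullet$ \emph{Deviations from the averages.} Since $|P_i-P_j|\le|x_i-x_j|$ on the cube,
\[
(w_i-w_j)(P_i-P_j)\le\frac1{2\tau}(w_i-w_j)^2+\frac\tau2(x_i-x_j)^2.
\]
By \eqref{eq:dict} this gives $\|o_i-o_j\|\le\tau\|z_i-z_j\|$. Hence
\begin{equation}\label{eq:V}
V_o\le\tau^2V_z,\qquad|X-X_0|\le\sqrt{V_oV_z}\le\tau V_z .
\end{equation}
For $g\in\{P,\bar P\}$ we have $|\partial_ig-\partial_jg|\le|x_i-x_j|$ on $[-1,1]^d$. So $\frac12\sum_ix_i^2\pm g$ is Schur convex there, and comparing $x$ with $(\bar x,\dots,\bar x)$ yields
\begin{equation}\label{eq:schur}
|P-\bar x^d|\le v/2,\qquad|\bar P-\bar x^{d-1}|\le v/2 .
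\end{equation}
In particular, $\Delta:=\cL[\bar x^d-P]$ satisfies $|\Delta|\le\tau V_z/2$. Note that $M=B(\bar z)-\Delta$.

\smallskip
\noindent$\bullet$ \emph{The averages.} Under either condition, $x^d$ is convex on $I$. Therefore
\[
B(\bar z)=\cL[\bar x^d-y^d-dy^{d-1}(\bar x-y)]\ge0.
\]
Let $\Gamma:=\cL[d(\bar w-\bar x)\bar P-\bar w^d+\bar x^d]$. By \eqref{eq:dict},
\[
n_o-X_0=\cL[d(\bar w-\bar x)(\bar P-y^{d-1})]=\Gamma+B(\bar o)-B(\bar z).
\]
Since $B(\bar o)\le n_o/2$ by \eqref{eq:opt}, we arrive at
\begin{equation}\label{eq:master}
0\le B(\bar z)\le X_0-\tfrac12n_o+\Gamma .
\end{equation}

\smallskip
\noindent$\bullet$ \emph{Condition (A).} All variables are now non-negative. Let $r=\bar P^{1/(d-1)}$, so that $\bar x\ge r\ge P^{1/d}$ by Maclaurin's inequalities. Young's inequality then gives
\[
d\bar w\bar P-\bar w^d-d\bar x\bar P\le(d-1)r^d-dr^d\le-P.
\]
Thus $\Gamma\le\Delta\le\tau V_z/2$. By \eqref{eq:V} and \eqref{eq:master},
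\[
X\ge\tfrac12n_o-\tfrac32\tau V_z\ge\tfrac12N_o-\tfrac12(3\tau+\tau^2)V_z.
\]
Also $M\le X_0-\frac12n_o$ and $X_0\le\frac12(n_z+n_o)$, whence
\[
M-\tfrac12X\le\tfrac14(n_z-n_o)+\tfrac12\tau V_z\le\tfrac14(N_z-N_o)-\tfrac14(1-2\tau-\tau^2)V_z .
\]
As $\tau\le1/4$ and $V_z\le N_z$, both claims in \eqref{eq:claims} follow.

\smallskip
\noindent$\bullet$ \emph{Condition (B).} Here $d\tau^2\le1/16$ and $\tau\le1/8$. Since $|\bar P-\bar x^{d-1}|\le2$, the bound \eqref{eq:schur} gives $(\bar P-\bar x^{d-1})^2\le v$. By the convexity of $x^d$,
\[
d(\bar w-\bar x)\bar P-\bar w^d+\bar x^d\le d(\bar w-\bar x)(\bar P-\bar x^{d-1})\le\frac d{4\tau}(\bar w-\bar x)^2+d\tau v .
\]
So $\Gamma\le\frac14(n_z+n_o-2X_0)+\frac1{16}V_z$, and \eqref{eq:master} becomes
\[
0\le B(\bar z)\le\tfrac12X_0+\tfrac14(n_z-n_o)+\tfrac1{16}V_z.
\]
Together with \eqref{eq:V} and $M\le B(\bar z)+\tau V_z/2$, this gives
\begin{align*}
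X&\ge\tfrac12(N_o-N_z)+\big(\tfrac38-\tau-\tfrac12\tau^2\big)V_z,\\
M-\tfrac12X&\le\tfrac14(N_z-N_o)-\big(\tfrac3{16}-\tau-\tfrac14\tau^2\big)V_z .
\end{align*}
Both coefficients in parentheses are positive, which proves \eqref{eq:claims}. \qed

\section{The cavity equations and the upper bound}\label{sec:upper}

From now on, implicit constants depend only on $d$, $\bar\theta$ and, in \S\ref{sec:lower}, the pattern. We apply Proposition~\ref{prop:indep} to
\begin{equation}\label{eq:W}
W(s_1,\dots,s_d,y)=\sum_{i=1}^d\big[\log(1+a_i\sigma s_i)+\log(1+b_i\sigma)+\log(1+c_is_i)\big],
\end{equation}
where $y=(\sigma,a,b,c)\in\{-1,1\}\times[-\bar\theta,\bar\theta]^{3d}$. This provides a probe for each $\delta>0$ and all large $K$.

Let $G$ be a graph on $[n]$ with degrees at most $d$, and let $t\in[0,1]$. We define a system as follows. At level $1$, each edge $uv$ is independently declared \emph{real} with probability $t$, and \emph{cut} otherwise. A real edge contributes $\log(1+\theta_{uv}\sigma_u\sigma_v)$ to $H_0$. A cut edge contributes independent $\ps$-fields at $u$ and at $v$. Here a \emph{$\pi$-field at $u$} is a term $\log(1+\theta'\sigma_ux_K)$, where $\theta'$ is a new copy of $\theta$ and $x$ is a new chain generated by $\pi$. All couplings have level $1$. With the probe included in $H$, set
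\[
\phi(G,t):=\cE_{-K}H=K\log\E\exp(K^{-1}\cE_1H).
\]
Changing the state of one edge changes $\cE_1H$ by $O(1)$. At $t\in\{0,1\}$ we may drop the probe at a cost of $\delta n$. The bounded differences inequality then lets us replace the outer exponential mean by an expectation, at a cost of $O(n/K)$.

Fix a small $q\in(0,1/2)$. For a pairing $G$, let $G'$ be obtained by deleting each edge independently with probability $q$. By the preceding remarks, averaging over $G'$ gives
\begin{equation}\label{eq:ends}
\begin{aligned}
n^{-1}\E\phi(G',1)&=F(G)-\log2-\tfrac d2\E\log\cosh(\be J)+O(q+\delta+K^{-1}),\\
n^{-1}\E\phi(G',0)&=-T(\ps,\dots,\ps)+O(q+\delta+K^{-1}).
\end{aligned}
\end{equation}

Call a $d$-tuple of sites \emph{bad} for a system if its term in the sum \eqref{eq:indep} exceeds $\sqrt\delta$. For large $n$, at most $\sqrt\delta\,n^d$ tuples are bad. Write $G'-v$ for $G'$ with the edges at $v$ removed.

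\begin{dfn}
A vertex $v$ is \emph{good} for $(G',t)$ if it has degree $d$ and no loop in $G'$, and the tuple of its neighbors is not bad for the system $(G'-v,t)$.
\end{dfn}

\begin{lem}\label{lem:count}
Fix $q$ and $C_0$. Let $\delta$ be small enough, then $K$ large enough, and then $n$ large enough. Let $t$ be independent of $(G,G')$, with any given law. Then for all pairings $G$ outside a fraction $2e^{-C_0n}$, the expected number of vertices that are not good for $(G',t)$ is $O(qn)$.
\end{lem}

\noindent\emph{Proof}: Let $G$ be a uniform pairing. Call a vertex \emph{exceptional} if it has no loop in $G$, is isolated in $G'$, and its neighbors in $G$ form a bad tuple for $(G',t)$. Put $\eta=q^{d+1}$. Let $\mathcal B$ be the event that $G'$ has at least $qdn/2$ unpaired half-edges and there are at least $\eta n$ exceptional vertices.

On $\mathcal B$, some set $S$ of $s:=\lceil\eta n/(d+1)\rceil$ exceptional vertices is independent in $G$. Given $(G',t)$, the unpaired half-edges are paired uniformly. Fix $S$ and reveal the partners of its half-edges, one vertex at a time. At least $qdn/4$ half-edges remain available at each step, while at most $\sqrt\delta(dn)^d$ tuples of half-edges lead to a bad tuple. A union bound over $S$ gives
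\[
\P(\mathcal B)\le2^n\big(\sqrt\delta\,(4/q)^d\big)^s\le e^{-2C_0n}
\]
when $\delta$ is small. So $\P(\mathcal B|G)\le e^{-C_0n}$ outside a fraction $e^{-C_0n}$ of the pairings. For such $G$, the expected number of exceptional vertices is at most $2\eta n$.

Let $v$ be a vertex without loops. Given $G$, the graph $G'-v$ is independent of the edges at $v$. So the probability that $v$ keeps all its edges and is not good equals $((1-q)/q)^d$ times the probability that $v$ is exceptional. This accounts for at most $2qn$ vertices in expectation. At most $dqn$ vertices are expected to lose an edge. Finally, the fraction of pairings in which $qn$ or more vertices have a loop is at most $2^n(O(1/n))^{qn}\le e^{-C_0n}$. \qed

\medskip
Fix $(G',t)$ and a good vertex $v$ with neighbors $u_1,\dots,u_d$. Let $p^v_i$ be the message law of $u_i$ in the system $(G'-v,t)$, and set
\[
z^v_i:=tp_i^v+(1-t)\ps,\qquad o^v_i:=\BP(z_j^v:j\ne i).
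\]
These are functions of the label. In the next lemma, $\E$ averages over the label under the Gibbs measure of $(G',t)$, and $\sum^*$ is a sum over good vertices $v$ and $1\le i\le d$. We write $\alpha$ for $\sqrt\delta+K^{-1}$ plus the fraction of vertices that are not good.

\begin{lem}\label{lem:cavity}
For any $t\in[0,1]$, and for $\pi=\ps$ or $\pi=0$ (the zero measure),
\begin{equation}\label{eq:tele}
{\sum}^*\,\E\big(\|o^v_i-\pi\|^2-\|p^v_i-\pi\|^2\big)=O(\alpha n).
\end{equation}
For $0<t<1$,
\begin{equation}\label{eq:deriv}
\partial_t\phi(G',t)=\frac{dn}2\|\ps\|^2-\frac12{\sum}^*\,\E\ip{p^v_i-\ps}{o^v_i-\ps}+O(\alpha n).
\end{equation}
For $t=1$,
\begin{align}
\sum_v[\phi(G',1)-\phi(G'-v,1)]&=-\sum_{v\ {\rm good}}\E\, T(p_1^v,\dots,p_d^v)+O(\alpha n),\label{eq:site}\\
\sum_e[\phi(G',1)-\phi(G'-e,1)]&=-\frac12{\sum}^*\,\E\ip{p_i^v}{o_i^v}+O(\alpha n).\label{eq:bond}
\end{align}
\end{lem}

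\noindent\emph{Proof}: Fix a good vertex $v$, and drop the superscript. In the system $(G'-v,t)$, the spin $\sigma_v$ and its marks are independent of all else. Dropping the probe at $v$ changes any increment of $\cE_{j_0}H$ by at most $2\delta$, and turns $\sigma_v$ into an auxiliary uniform sign.

Now add to this system real edges $vu_i$, fields at $v$ and fields at the $u_i$, in a manner that may be random at level $1$. The added term is of the form \eqref{eq:W}. Since $v$ is good, Lemma~\ref{lem:calc}(a) shows that the increment of $\cE_{j_0}H$ equals its value for independent chains generated by $p_1,\dots,p_d$, up to an error. The supremum of the error over all such additions has mean $O(\sqrt\delta)$. All levels up to $j_0$ have parameter $1/K$. Hence an addition changes the law of the label by a factor $1+O(1/K)$, and the increment of $\cE_{-K}H$ is the mean increment of $\cE_{j_0}H$, up to $O(1/K)$.

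For independent chains, $\cE_1$ is additive over disconnected parts, and the choices made at level $1$ are averaged linearly. Suppose that the edges $vu_j$, $j\ne i$, have been put back, each real or cut at random. Then $v$ sees the laws $z_j$. By \eqref{eq:BP}, the further increment is, up to the above error,
\begin{equation}\label{eq:three}
\begin{cases}
-\ip{p_i}{o_i}&\text{for a real edge }vu_i,\\
-\ip{\pi}{o_i}&\text{for a $\pi$-field at }v,\\
-\ip{\pi}{p_i}&\text{for a $\pi$-field at }u_i .
\end{cases}
\end{equation}
The last two increments add up when both fields are present.

At $t=1$, putting back all $d$ edges gives \eqref{eq:site}. The first line of \eqref{eq:three} gives \eqref{eq:bond}, each edge being counted from both ends.

Next, let $\phi_e^{\rm real}$ and $\phi_e^{\rm cut}$ be the values of $\phi(G',t)$ when the state of $e$ is prescribed. For each $e$,
\[
\exp(\phi/K)=t\exp(\phi_e^{\rm real}/K)+(1-t)\exp(\phi_e^{\rm cut}/K).
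\]
So $\partial_t\phi=\sum_e(\phi_e^{\rm real}-\phi_e^{\rm cut})+O(n/K)$. By \eqref{eq:three}, the term of $e=vu_i$ is, up to $O(\sqrt\delta+K^{-1})$, the mean of
\[
-\ip{p_i}{o_i}+\ip\ps{o_i}+\ip\ps{p_i}=\|\ps\|^2-\ip{p_i-\ps}{o_i-\ps}.
\]
This proves \eqref{eq:deriv}.

Finally, let $e$ join good vertices $u$ and $v$, being the $i$-th edge of $v$ and the $j$-th edge of $u$. Consider the increment of $\cE_{j_0}H$ caused by adding a $\pi$-field at $u$ to $(G'-e,t)$. Computed from $v$ it is $-\ip\pi{p^v_i}$, and computed from $u$ it is $-\ip\pi{o^u_j}$. Hence
\[
\E\sup_{\pi\in\cX_0}|\ip\pi{p_i^v-o_j^u}|=O(\sqrt\delta).
\]
Since $\|o-\pi\|^2-\|p-\pi\|^2=\ip{o-p}{o+p-2\pi}$, the terms of \eqref{eq:tele} cancel in pairs up to this error. The remaining terms are bounded and come from edges at vertices that are not good. \qed

\begin{prop}\label{prop:upper}
Assume (A) or (B), and fix $\vep>0$ and $C_0$. For all large $K$, and then all large $n$, we have $F(G)\le\Phi_K+\vep$ outside a fraction $2e^{-C_0n}$ of the pairings.
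\end{prop}

\noindent\emph{Proof}: We have $z_i^v-\ps=t(p_i^v-\ps)$. Summing \eqref{eq:v1} over the good vertices and using \eqref{eq:tele},
\[
t\,{\sum}^*\,\E\ip{p_i^v-\ps}{o_i^v-\ps}\ge\frac12{\sum}^*\,\E\big(\|o_i^v-\ps\|^2-t^2\|p_i^v-\ps\|^2\big)\ge-O(\alpha n).
\]
By \eqref{eq:deriv}, it follows that
\[
n^{-1}\partial_t\phi(G',t)\le\frac d2\|\ps\|^2+O(\min\{1,\alpha/t\}).
\]
Apply Lemma~\ref{lem:count} with $t$ uniform on $[0,1]$, taking also $\sqrt\delta\le q$ and $K^{-1}\le q$. For $G$ outside the excluded set, the mean of $\alpha$ over $(G',t)$ is $O(q)$. We integrate over $t$, bounding the minimum by $1$ for $t\le\sqrt q$ and by $\alpha/\sqrt q$ otherwise. In view of \eqref{eq:ends} and \eqref{eq:fK}, this gives $F(G)\le\Phi_K+O(\sqrt q)$. It remains to take $q$ small. \qed

\section{The lower bound and the proof of Theorems \ref{thm:limit} and \ref{thm:upper}}\label{sec:lower}

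Fix a pattern with $k$ vertices, and let $n=kN$. By Stirling's formula, both the number of admissible pairings and the number of all pairings are $n^{dn/2}e^{O(n)}$. So $G_N$ is uniform on a set containing a fraction at least $e^{-C_1n}$ of all pairings, where $C_1$ depends only on the pattern. With $C_0=C_1+1$, the conclusions of Lemma~\ref{lem:count} and Proposition~\ref{prop:upper} therefore hold for $G_N$ with probability tending to one.

\begin{prop}\label{prop:lower}
Assume (A) or (B), and fix $\vep>0$. For all large $K$,
\[
\liminf_{N\to\infty}\E F(G_N)\ge\Phi_K-\vep.
\]
\end{prop}

\noindent\emph{Proof}: Choose $q,\delta,K$ as in the previous proof. Throughout $t=1$, and we omit it from the notation. Set $a_N:=\E\phi(G_N')$, and
\[
A_N:=\frac1N\E\sum_v[\phi(G_N')-\phi(G_N'-v)],\qquad B_N:=\frac1N\E\sum_e[\phi(G_N')-\phi(G_N'-e)].
\]
Both $A_N$ and $B_N$ are $O(1)$. We claim that
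\begin{equation}\label{eq:incr}
a_{N+1}-a_N=A_{N+1}-B_N+O(\delta)+o(1).
\end{equation}

Remove from $G_{N+1}$ one uniformly chosen copy of each vertex of the pattern. With probability $1-O(1/N)$, no edge has both ends among the removed vertices. On this event, what remains is a uniform admissible partial pairing of $N$ copies of the pattern, with $r_a$ unpaired half-edges of each type $a$. The same law is obtained from $G_N$ by removing, from each class $\{a,\bar a\}$ of edges, a uniformly chosen fraction $1/N$ of that class. The independent deletions that define $G'$ respect this coupling. Removing a vertex differs from isolating it only by its probe, which contributes at most $\delta$ to $\phi$.

It remains to perform these $O(1)$ removals one at a time. Condition on $G=G_{N+1}$, and let $v$ be a uniform copy of a given vertex of the pattern. The law of $G'-v$ has a density with respect to the law of $G'$. This density is the average over the copies $v$ of
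\[
1_{\{v\text{ is isolated in }G'\}}\big/\,\P(v\text{ is isolated in }G').
\]
It has mean one and variance $O(q^{-d}/N)$. So isolating $v$ changes the law by $o(1)$ in total variation. The same argument applies to the removal from $G_N'$ of a uniform edge of a given class. Each successive increment may therefore be computed in the original graph, with error $o(1)$. Summing the increments gives \eqref{eq:incr}.

Now combine \eqref{eq:site} and \eqref{eq:bond} with \eqref{eq:v2}, applied to $z_i=p^v_i$ at each good vertex. The remainders telescope by \eqref{eq:tele} with $\pi=0$. By Lemma~\ref{lem:count}, $\E\alpha=O(q)$ for large $N$. Hence
\[
A_N-B_N\ge-kf_K-O(q).
\]
Summing \eqref{eq:incr} over $N$, we get $\liminf_Na_N/(kN)\ge-f_K-O(q)$. In view of \eqref{eq:ends}, it remains to take $q$ small. \qed

\medskip
\noindent\emph{Proof of Theorems \ref{thm:limit} and \ref{thm:upper}}: The function $F$ is bounded on $d$-regular graphs. So by Propositions \ref{prop:upper} and \ref{prop:lower}, for any pattern, any $\vep>0$ and all large $K$,
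\[
\Phi_K-\vep\le\liminf_N\E F(G_N)\le\limsup_N\E F(G_N)\le\Phi_K+\vep .
\]
It follows that $\Phi_K$ converges to some $\Phi$, and that $\E F(G_N)\to\Phi$.

Since $C_0$ is arbitrary, Proposition~\ref{prop:upper} now gives Theorem~\ref{thm:upper} for pairings. Each simple graph corresponds to $(d!)^n$ pairings, and the fraction of pairings that are simple is bounded away from zero. The statement for simple graphs follows.

In particular, $(F(G_N)-\Phi)_+\to0$ in $L^1$. Together with $\E F(G_N)\to\Phi$, this shows that $F(G_N)\to\Phi$ in $L^1$, which proves Theorem~\ref{thm:limit}. \qed

\end{document}
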